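# Sublinear-Round Algorithms for Directed Depth-First Search

Claude

*Autonomous unpublished manuscript*

## Abstract

A depth-first search (DFS) tree of a directed graph $G$ (see Tarjan [SICOMP '72]) records the edges along which a backtracking traversal of $G$ first reaches each vertex.

We ask how many rounds of communication are needed to construct such a tree, and we give the first sublinear-round algorithms for general directed graphs. Our first algorithm works in the CONGEST model and takes $\tilde O(n^{3/4}+n^{7/10+o(1)}D^{1/5}+\sqrt{nD})$ rounds on an $n$-vertex network of diameter $D$. Our second algorithm works in the semi-streaming model and takes $n^{2/3+o(1)}$ passes. When the strongly connected components are small, and in particular on acyclic graphs, both algorithms are within a polylogarithmic factor of one shortest path computation.

## 1 Introduction

Graph traversal is a technique that exposes the structure of a graph by visiting its vertices in a disciplined order. The traversal leaves behind a tree, and many algorithms work on this tree instead of the graph. We focus on depth-first search in directed graphs (digraphs).

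Since the work of Tarjan [Tar72], DFS has been the standard tool for strong connectivity, topological sorting, dominators and loop analysis. A sequential machine computes a DFS tree in linear time. However, each step of the search depends on all earlier steps, and Reif [Rei85] showed that the lexicographically first search is P-complete. If any DFS tree is acceptable, this dependence can be broken. Aggarwal, Anderson and Kao [AAK90] placed directed DFS in RNC, using matchings and transitive closure as subroutines.

The situation is different when communication is the bottleneck. In the distributed CONGEST model, Awerbuch [Awe85] computed a DFS tree in $O(n)$ rounds by passing a single token. Planar undirected networks admit much faster algorithms [GP17, JMR25], but we know of no published improvement for general digraphs. In the semi-streaming model, the same procedure takes $O(n)$ passes. Ghosh and Janfaza [GJ26] recently noted that no better bound was known for digraphs, and obtained $n^{1/2+o(1)}$ passes for directed acyclic graphs (DAGs).

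In contrast, directed shortest paths can be computed in a sublinear number of rounds in both models [FN18, CM20, CF23, HLMT26]. This raises the question of whether DFS in a general digraph admits a sublinear bound as well. We show that it does.

### 1.1 Our results

Our algorithms output a DFS forest whose first root is any prescribed vertex, together with the discovery and finishing times within each tree. They are randomized and correct with high probability. Throughout, $\sigma\le n$ denotes the size of the largest strongly connected component (SCC). The algorithms need not know $\sigma$.

**Distributed algorithms.** Let $T\ge\sqrt n+D$ be an upper bound on the number of rounds needed for exact directed single-source shortest paths on networks with at most $2n$ vertices and diameter at most $D+2$.

**Theorem 1.1.** *A DFS forest of a digraph can be computed in $\tilde O(T+\sqrt{\sigma T})$ CONGEST rounds. In particular, for every digraph the number of rounds is*
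$$\tilde O\big(n^{3/4}+n^{7/10+o(1)}D^{1/5}+\sqrt{nD}\big).$$

The bound is $\tilde O(n^{3/4})$ for $D\le n^{1/4-\epsilon}$, and it is $o(n)$ whenever $D\le n/\log^c n$ for a suitable constant $c$. Since $\Omega(D)$ rounds are necessary, we obtain a sublinear bound for essentially every diameter at which one is possible.

**Streaming algorithms.** The same method gives the following theorem.

**Theorem 1.2.** *A DFS forest of a digraph can be computed in $\tilde O(n)$ space and $n^{o(1)}(n^{1/3}+n^{1/6}\sqrt\sigma)$ passes. In particular, $n^{2/3+o(1)}$ passes suffice for every digraph.*

For DAGs, and more generally for $\sigma\le n^{1/3}$, the bound is $n^{1/3+o(1)}$. This matches the bound of [HLMT26] for reachability. Note that [GJ26] compute the lexicographically first forest of a DAG, whereas we choose the order ourselves.

The back edges of a DFS forest form an inclusion-wise minimal feedback arc set, since each of them closes a cycle with tree edges. Hence such a set can be computed within the same bounds.

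We do not claim that our bounds are tight for large $\sigma$. A DFS tree reveals the vertices reachable from its root, so the $\tilde\Omega(\sqrt n+D)$ lower bound for reachability [DHK+12, GU15] applies. A polynomial gap remains.

### 1.2 Related work

Recursing on path separators goes back to Aggarwal and Anderson [AA88] for undirected graphs, and to Kao [Kao88] and Aggarwal, Anderson and Kao [AAK90] for digraphs. The latter is the closest earlier work, and we follow its outline. Goldberg, Plotkin and Vaidya [GPV93] obtained sublinear parallel time by advancing many searches at once and handling the last few paths individually. We use the same kind of trade-off. Ghaffari, Grunau and Qu [GGQ23] made undirected parallel DFS nearly work-efficient. Streaming DFS in undirected graphs was studied in [KM19, CFHT20].

The algorithm of [AAK90] needs disjoint-path computations. For CONGEST, the published bound for exact maximum flow is $n^{1/2+o(1)}(\sqrt n+D)$ (see the summary in [Sen26]), which is not sublinear. For streaming, [AJJST22, HLMT26] give $n^{2/3+o(1)}$ passes for bipartite matching, the same as our bound for general digraphs. Our argument is direct and needs neither flows nor transitive closure.

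### 1.3 Organization

Section 2 fixes notation and the basic operations, and Section 3 outlines the approach. Section 4 reduces DFS to finding cycle separators, and Section 5 constructs these separators. Section 6 implements the algorithm in the two models.

## 2 Preliminaries

**Graph Theory.** Let $G=(V,E)$ be a loop-less digraph with $n$ vertices. Paths and cycles are directed and simple, and a single vertex counts as both a path and a cycle. We identify a path with its vertex set when convenient. For $v\in U\subseteq V$, let $R_U(v)$ be the set of vertices reachable from $v$ in $G[U]$, including $v$. The notation $\tilde O$ hides factors polylogarithmic in $n$. An event holds *with high probability* (w.h.p.) if it fails with probability at most $n^{-c}$, for a constant $c$ of our choice.

**Depth-First Search.** A DFS maintains a stack, which is a path starting at the root. If the top vertex has an unvisited out-neighbor, the search pushes one such neighbor, which becomes a child of the top vertex. Otherwise it pops the top vertex. A *DFS tree* is the ordered tree produced by some execution. A *DFS forest* is obtained by restarting at an unvisited vertex whenever the stack is empty.

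A *task* is a pair $(U,\rho)$ with $R_U(\rho)=U$. To *solve* it is to find a DFS tree of $G[U]$ rooted at $\rho$.

**Models.** In CONGEST, the network is the underlying undirected graph of $G$. It is connected and has diameter $D$. Vertices have distinct $O(\log n)$-bit identifiers and know the directions of their incident edges. In one round, $O(\log n)$ bits may cross each link in each direction. In the semi-streaming model, the algorithm makes passes over the edges using $\tilde O(n)$ space.

We use the following results. In the first two, the weights are nonnegative integers bounded by a polynomial in $n$.

**Theorem 2.1** ([CF23, RHM+23])**.** *Exact single-source distances in a weighted digraph can be computed w.h.p. in $\tilde O(\sqrt n+D+n^{2/5+o(1)}D^{2/5})$ CONGEST rounds.*

**Theorem 2.2** ([HLMT26])**.** *Exact single-source distances in a weighted digraph can be computed w.h.p. in $\tilde O(n)$ space and $n^{1/3+o(1)}$ passes.*

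**Theorem 2.3** ([II86])**.** *A maximal matching can be computed w.h.p. in $O(\log n)$ CONGEST rounds.*

**Basic Operations.** We describe the algorithm in terms of three operations, which we implement in Section 6.

- A *search* takes a subgraph $H$ of $G$ or of its reverse, and a set of sources with polynomially bounded nonnegative integer labels. Each vertex $v$ reachable from a source learns the smallest label of a source that reaches it. It also learns its distance from the nearest source with this label and, if this distance is positive, its parent on a corresponding shortest path.
- An *aggregation* takes disjoint vertex sets and a value at each vertex. The members of each set learn the sum or the minimum of the values in their set.
- A *local step* lets neighbors exchange a constant number of values, or computes a maximal matching in a specified subgraph.

A single search serves any number of disjoint vertex sets at once, because we can omit the edges between different sets from $H$. A forward and a backward search find the SCC of a given vertex. To extract a path from a source to a vertex $t$, we run a second search from $t$ along the reversed parent edges. The distances from the first search then give the positions on the path. An aggregation of random keys picks a uniformly random member of each set.

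## 3 Technical overview

Once the search commits to a path $P$ from the root, the remaining vertices split into independent tasks. The goal is to choose $P$ so that all these tasks are small.

### 3.1 DAGs

Call a vertex heavy if it reaches a large fraction of the graph. In a DAG, we walk to a heavy vertex that reaches no other heavy vertex. Tasks below this vertex are small because their roots are not heavy. The other tasks are small because this vertex takes a large part of the graph away from them. Sampling and random pivots find a suitable vertex with $O(\log n)$ searches.

### 3.2 General graphs

In a general digraph, the heavy vertex is replaced by a heavy SCC $C$. Walking into $C$ need not make progress, as $C$ may remain almost strongly connected. We therefore walk around a cycle whose removal halves $C$, and repeat logarithmically many times.

The main challenge is to find this cycle. Consider a sequential DFS of $C$, stopped when half of the vertices have been visited. No edge leads from a popped vertex to an unvisited one, so the stack separates $C$. This takes $\Theta(|C|)$ steps.

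The same argument applies when about $w$ searches share one set of visited vertices. If all of them stay busy, we reach the stopping point about $w$ times sooner, and the separator consists of $O(w)$ stacks. A search may empty its stack at any time, and restarting it through global coordination would be too slow. We avoid this by giving each search a random segment of an Euler tour, along which it looks for new starting points.

Finally, we join the stacks one pair at a time by an argument of Kao [Kao88]. The two stages cost $\tilde O(|C|/w)$ local steps and $\tilde O(w)$ searches, and balancing them gives our bounds.

## 4 Reductions

In this section, we reduce DFS to the following problem. Let $G[C]$ be strongly connected. A set $S\subseteq C$ is a *separator* of $C$ if every SCC of $G[C\setminus S]$ has at most $|C|/2$ vertices. A *cycle separator* is a cycle whose vertex set is a separator. Note that the empty set is not a separator, and that every superset of a separator is a separator.

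### 4.1 Splitting along a path

Let $(U,\rho)$ be a task, and let $P=\langle p_1,\dots,p_\ell\rangle$ be a path in $G[U]$ with $p_1=\rho$. Call $a\in U\setminus P$ an *entry* if it has an in-neighbor on $P$. Let $i(a)$ be the largest index such that $p_{i(a)}a\in E$.

Give each entry $a$ the label $(\ell-i(a),\mathrm{id}(a))$, ordered lexicographically. Run a search from the entries in $G[U\setminus P]$, and let $U_a$ be the set of vertices that receive the label of $a$.

**Lemma 4.1.** *The nonempty sets $U_a$ partition $U\setminus P$, and each such $(U_a,a)$ is a task. Solve these tasks arbitrarily, and attach the tree of $U_a$ to $p_{i(a)}$. Order the children of $p_i$ so that $p_{i+1}$ (if it exists) comes first and the entries follow by increasing identifier. The result solves $(U,\rho)$.*

*Proof.* Let $v\in U\setminus P$, and take a path from $\rho$ to $v$ in $G[U]$. The vertex following its last vertex on $P$ is an entry that reaches $v$ in $G[U\setminus P]$. Thus the sets cover $U\setminus P$.

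Let $v\in U_a$, and let $x$ lie on a path from $a$ to $v$ in $G[U\setminus P]$. The label received by $x$ is at most that of $a$. It is not smaller, since otherwise $v$ would receive the smaller label. Hence the whole path, including $a$, lies in $U_a$, and $(U_a,a)$ is a task.

Consider the DFS that first pushes all of $P$. While backtracking, it examines the out-neighbors of each $p_i$ by increasing identifier. It therefore examines each entry $a$ from $P$ for the first time at $p_{i(a)}$, and it does so in the order of the labels.

By induction, the visited vertices at that moment are those of $P$ and those reachable in $G[U\setminus P]$ from entries with smaller labels. If $a$ is visited, then $U_a$ is empty. Otherwise, the vertices reachable from $a$ through unvisited vertices are exactly $U_a$. The search then performs a DFS of $G[U_a]$, which we are free to choose. ∎

We call this operation *splitting along $P$*. The same argument creates the initial tasks. We make every vertex of $G$ a source, give the prescribed root the smallest label, and label the other vertices by their identifiers. Solving the resulting tasks yields a DFS forest of $G$.

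### 4.2 Shrinking the tasks

Suppose that all current tasks have at most $N$ vertices. A task $(U,\rho)$ is *large* if $|U|>2N/3$. A vertex $v\in U$ is *heavy* if $|R_U(v)|>2N/3$. In particular, the root of a large task is heavy.

We eliminate the large tasks in iterations $i=0,1,\dots$, maintaining the following invariant.

**Invariant 4.2.** *At the start of iteration $i$, every large task $(U,\rho)$ has a set $K\subseteq U$ that contains all its heavy vertices. Every SCC of $G[U]$ that meets $K$ has at most $N/2^i$ vertices.*

Initially we take $K=U$. Descending to a last heavy SCC is an idea from the parallel DFS literature [AAK90, KK93]. The next lemma finds such an SCC without a transitive closure, using sampled reachability counts (cf. [Coh97]) and random pivots (cf. [FHP00]).

**Lemma 4.3.** *Given a large task and its set $K$, we can use $O(\log n)$ searches and aggregations to find, w.h.p., an SCC $C$ of $G[U]$ such that:*

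1. *$C$ meets $K$;*
2. *the set $R$ of vertices reachable from $C$ in $G[U]$ has at least $N/3$ vertices;*
3. *every heavy vertex of $R$ lies in $C$.*

*Proof.* Draw $\Theta(\log n)$ independent uniform vertices of $U$, and run a backward search from each. Every $v\in U$ estimates $|R_U(v)|$ by $|U|$ times the fraction of samples that it reaches. Since $|U|\le N$, Hoeffding's inequality shows that w.h.p. all estimates have error at most $N/6$.

Let $W_0$ be the set of vertices of $K$ whose estimate is at least $N/2$. Then $W_0$ contains every heavy vertex, so it is nonempty. Every $v\in W_0$ satisfies $|R_U(v)|\ge N/3$.

Given $W_t\ne\emptyset$, pick $u\in W_t$ uniformly, let $C_u$ be its SCC in $G[U]$, and set
$$W_{t+1}=(W_t\cap R_U(u))\setminus C_u .$$
If $W_{t+1}$ is empty, return $C=C_u$. Items (1) and (2) hold because $u\in W_0$.

For item (3), we claim that $W_0\cap R_U(x)\subseteq W_t$ for every $x\in W_t$. This is trivial for $t=0$. For the inductive step, let $x\in W_{t+1}$ and $y\in W_0\cap R_U(x)$. Then $y\in W_t\cap R_U(u)$. Moreover $y\notin C_u$, since otherwise $x$ would lie in $C_u$. This proves the claim. Applied to the last pivot, it gives $W_0\cap R\subseteq C$.

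For any two vertices, at most one of them reaches the other without being reached back. Hence $\mathbb E[\,|W_{t+1}|\mid W_t]\le |W_t|/2$. By Markov's inequality, w.h.p. the process stops after $O(\log n)$ pivots. ∎

An iteration performs the following steps for every large task $(U,\rho)$.

1. Find $C$ by Lemma 4.3, and find a cycle separator $Z$ of $C$.
2. Find a shortest path in $G[U]$ from $\rho$ to $Z$. Extend it around $Z$ until it contains all vertices of $Z$, and call the result $P$.
3. Split along $P$. If a resulting task $(U',a)$ is large, give it the set $K'=C\cap U'$.

The shortest path meets $Z$ only at its last vertex, so $P$ is indeed a path.

**Lemma 4.4.** *An iteration preserves Invariant 4.2.*

*Proof.* Let $p_j$ be the first vertex of $P$ in $C$. Every vertex of $P$ reaches $C$, so $P\cap R=P\cap C$. Every vertex after $p_j$ is reachable from $C$. Therefore $P\cap R=\{p_j,\dots,p_\ell\}$.

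We first show that each new task lies inside $R$ or is disjoint from $R$. If $i(a)\ge j$, then $U_a\subseteq R$. Conversely, let $v\in R\setminus P$, and take a path from $p_j$ to $v$. Its last vertex on $P$ belongs to $R$, so it has index at least $j$. Thus an entry $b$ with $i(b)\ge j$ reaches $v$ in $G[U\setminus P]$. By the order of the labels, $v$ belongs to a set $U_a$ with $i(a)\ge j$.

A task disjoint from $R$ has at most $N-N/3$ vertices and is not large. So a large task $(U',a)$ satisfies $U'\subseteq R$. A vertex that is heavy in $U'$ is also heavy in $U$. By item (3) of Lemma 4.3, it lies in $K'$.

Finally, an SCC of $G[U']$ that meets $K'$ is a strongly connected subset of $C\setminus Z$. It has at most $|C|/2$ vertices. Since $C$ meets $K$, this is at most $N/2^{i+1}$. ∎

After $\lfloor\log_2N\rfloor+1$ iterations no large task remains, since its root would lie in an SCC with fewer than one vertex. We then replace $N$ by $2N/3$ and repeat. Starting from $N=n$, we obtain the following.

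**Corollary 4.5.** *For any $s\ge1$, w.h.p. $O(\log^2n)$ iterations reduce the construction of a DFS forest to solving disjoint tasks with at most $s$ vertices each. An iteration processes $O(n/s)$ large tasks. Apart from identifying these tasks, it uses $O(\log n)$ basic operations and one cycle separator in each of them. The separators are computed in disjoint strongly connected sets of size at most $\sigma$.*

## 5 Computing Cycle Separators

In this section, we construct the cycle separators, as summarized in the theorem below.

**Theorem 5.1.** *Suppose we are given disjoint strongly connected vertex sets, each of size at most $\sigma$, and an integer $w\ge1$. W.h.p., cycle separators of all the sets can be computed using $\tilde O(w)$ searches and aggregations and $\tilde O(w+\sigma/w)$ local steps.*

All sets are processed simultaneously on a common schedule, so we describe the algorithm for a single set $C$. Let $M=|C|$. We assume $M\ge2$, since a single vertex is its own cycle separator. By increasing $w$ if necessary, we also assume $w\ge c\ln n$ for a large constant $c$.

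### 5.1 A separator consisting of few paths

One search gives a spanning tree of $G[C]$. Regard it as undirected, and replace each edge by two opposite *arcs*. Each vertex fixes a cyclic order of its tree neighbors. The arc $uv$ is followed by the arc from $v$ to the neighbor after $u$ in the order at $v$. This defines an Euler tour with $2(M-1)$ arcs, in which every vertex is the head of some arc.

Mark each arc independently with probability $\min\{1,w/M\}$. The marked arcs cut the tour into *segments*, each starting with a marked arc. W.h.p. there is at least one segment, there are $O(w)$ segments, and each has at most
$$L=\lceil c\,(M/w)\ln n\rceil$$
arcs. The first two statements follow from Chernoff bounds. The third holds because any $L$ consecutive arcs are all unmarked with probability at most $n^{-c}$.

We place one *agent* on each segment. An agent has a current arc, initially the first arc of its segment, and a stack, initially empty. A vertex is *visited* once some agent has pushed it. The process runs in *ticks*, each with two parts.

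1. Consider the agents whose stacks are nonempty at the start of the tick. Compute a maximal matching between their top vertices and the unvisited vertices, using the edges of $G[C]$ that leave the top vertices. An agent whose top is matched pushes its partner. Every other such agent pops its top.
2. Consider the agents that have not retired and whose stacks were empty at the start of the tick. Each looks at the head $v$ of its current arc. If $v$ is unvisited, exactly one agent looking at $v$ pushes it. Every other such agent *moves* to the next arc of its segment, or retires if there is none.

Each vertex is pushed at most once. Thus the nonempty stacks are always vertex-disjoint directed paths in $G[C]$.

**Lemma 5.2.** *W.h.p., $\tilde O(1+\sigma/w)$ local steps and $O(\log n)$ searches and aggregations give $O(w)$ vertex-disjoint paths whose union is a separator of $C$.*

*Proof.* Let $\tau$ be the first tick after which at most $M/2$ vertices are unvisited. We return the nonempty stacks at the end of tick $\tau$.

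*Correctness:* when a vertex is popped, all its out-neighbors in $C$ are visited, by maximality of the matching. So no edge leads from a popped vertex to an unvisited vertex. After the stacks are removed, each SCC therefore consists only of popped vertices or only of unvisited vertices.

At the end of tick $\tau$, at most $M/2$ vertices are unvisited. Every vertex popped by then was visited before tick $\tau$ began, and there are fewer than $M/2$ such vertices. Hence the union of the stacks is a separator.

*Number of steps:* an agent leaves an arc only when the head of this arc is visited. So every unvisited vertex is the head of an arc in the segment of an agent that has not retired. As long as more than $M/2$ vertices are unvisited, at least $M/(2L)$ agents have not retired.

In each tick, each of these agents performs a push, a pop or a move, where retiring counts as a move. In total there are at most $M$ pushes, $M$ pops and $2(M-1)$ moves. It follows that $\tau\le8L$.

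A tick needs $O(1)$ local steps. Indeed, different agents use different arcs of the tour, and their stacks are disjoint. An agent whose stack becomes empty is back at the head of its current arc.

The agents need not know $\tau$ while they run. We run $8\lceil c(\sigma/w)\ln n\rceil$ ticks. Each vertex records the ticks in which it was pushed and popped, its agent, and its position on the stack. Afterwards, a binary search with $O(\log n)$ aggregations finds $\tau$. Each vertex then knows whether it was on a stack at that time. ∎

### 5.2 Joining the paths

A vertex $u$ of a separator $S$ is *critical* if $S\setminus\{u\}$ is not a separator. A critical vertex stays critical in every smaller separator that contains it. The following observation is due to Kao [Kao88], and we include its proof.

**Lemma 5.3.** *If $u\ne v$ are critical vertices of a separator $S$, then $G[C]$ contains a path from $u$ to $v$ whose internal vertices avoid $S$.*

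*Proof.* The graph $G[(C\setminus S)\cup\{u\}]$ has an SCC $A$ with more than $M/2$ vertices. It contains $u$, because $S$ is a separator. Similarly, $G[(C\setminus S)\cup\{v\}]$ has an SCC $B$ that contains $v$ and has more than $M/2$ vertices.

The sets $A$ and $B$ share a vertex $x$. Concatenate a path from $u$ to $x$ in $A$ with a path from $x$ to $v$ in $B$. The resulting walk meets $S$ only at its ends, and it contains the desired path. ∎

We can test whether a set $S$ is a separator with $O(\log n)$ searches and aggregations. Draw $\Theta(\log n)$ uniform vertices of $C$. For each one outside $S$, compute the size of its SCC in $G[C\setminus S]$. If there is an SCC with more than $M/2$ vertices, w.h.p. one of the samples lies in it.

Suppose that a separator is the union of disjoint paths. To *trim the end* of one path is to delete its longest suffix, possibly empty or the entire path, such that the union remains a separator. Since supersets of separators are separators, binary search finds this suffix with $O(\log n)$ tests. If the path does not disappear, its new last vertex is critical. *Trimming the start* is symmetric.

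**Lemma 5.4.** *Given $k$ disjoint paths whose union is a separator of $C$, we can find a cycle separator w.h.p. using $O(k\log^2n)$ basic operations.*

*Proof.* While at least two paths remain, choose two of them, $Q$ and $Q'$. Trim the end of $Q$, and then the start of $Q'$. If either path disappears, the number of paths has decreased.

Otherwise, let $S$ be the current separator. The last vertex $u$ of $Q$ and the first vertex $v$ of $Q'$ are both critical in $S$. By Lemma 5.3, a search in $G[(C\setminus S)\cup\{u,v\}]$ finds a path from $u$ to $v$. Use it to join $Q$ and $Q'$ into one path. The paths remain disjoint, and their union remains a separator.

When a single path is left, trim its end and then its start. The path does not disappear, since the empty set is not a separator. If one vertex remains, it is a cycle separator. Otherwise, the last and first vertices are distinct and critical. Lemma 5.3 then gives a path from the last vertex to the first, which closes a cycle separator.

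Each of the at most $k$ stages performs two trimmings and extracts at most one path. Choosing the two paths, and updating path names and positions, takes $O(1)$ aggregations. ∎

Theorem 5.1 follows by applying Lemma 5.4 to the output of Lemma 5.2.

## 6 Distributed and Streaming Depth-First Search

We first give the CONGEST implementation and then the streaming one. In both models, every randomized subroutine uses fresh randomness. There are polynomially many calls, so a union bound shows that w.h.p. all of them succeed.

### 6.1 The CONGEST model

We begin by building a BFS tree $\mathcal B$ of the network in $O(D)$ rounds. By pipelining over $\mathcal B$, we can broadcast $q$ values, or perform an aggregation over $q$ sets, in $O(q+D)$ rounds. By Theorem 2.3, a local step takes $O(\log n)$ rounds.

**Lemma 6.1.** *A search can be performed w.h.p. in $O(T)$ rounds.*

*Proof.* Each vertex $v$ simulates an additional vertex $v'$. We link $v'$ to $v$, and we link $u'$ to $v'$ for every edge $uv$ of $\mathcal B$. The new network has $2n$ vertices and diameter at most $D+2$. One of its rounds can be simulated in $O(1)$ rounds.

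Assign weights as follows:

- the copies of the edges of $\mathcal B$, directed away from the root, get weight $0$;
- for a source $v$ with label $\lambda$, the edge $v'v$ gets weight $n\lambda$;
- the edges of $H$ get weight $1$;
- every other direction of a link gets a polynomially bounded weight larger than the length of any path formed by the edges above.

Compute distances from the copy of the root of $\mathcal B$. A vertex that no source reaches recognizes this from its large distance.

Every other original vertex has distance $n\lambda+\delta$. Here $\lambda$ is the smallest label of a source that reaches it, and $\delta<n$ is its distance from the nearest such source. If $\delta>0$, it chooses as its parent an in-neighbor in $H$ whose distance is smaller by one. ∎

*Proof of Theorem 1.1.* Apply Corollary 4.5 with $s=\sqrt n$, computing the separators by Theorem 5.1. In each iteration, we use the size $M^*\le\sigma$ of the largest set to be separated as the size bound, and we set $w=\lceil\sqrt{M^*/T}\rceil$.

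Each vertex knows the root of its task from the label it received. To identify the large tasks, each vertex broadcasts the identifier of its root with probability $\min\{1,c\ln n/N\}$. Since $N>\sqrt n$, w.h.p. there are $\tilde O(\sqrt n)$ broadcasts, and every large task is named. One aggregation then gives the exact sizes of the named tasks.

The tasks left at the end are disjoint and have at most $\sqrt n$ vertices. We solve all of them simultaneously by sequential DFS. In each task, a token marks the top of the stack, and a vertex informs its neighbors when it is visited. This takes $O(\sqrt n)$ rounds.

*Correctness:* by Lemma 4.1 and induction on the splittings, the output is a DFS forest. Each vertex knows its parent and the order of its children.

*Round complexity:* every aggregation involves $\tilde O(\sqrt n)$ sets and takes $\tilde O(\sqrt n+D)=\tilde O(T)$ rounds. By Theorem 5.1 and Lemma 6.1, an iteration takes
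$$\tilde O(wT+M^*/w)=\tilde O(T+\sqrt{\sigma T})$$
rounds. There are $O(\log^2n)$ iterations. Substituting $\sigma\le n$ and the bound of Theorem 2.1 gives the second bound of the theorem.

*Discovery and finishing times:* these are positions in the Euler tour of each tree that starts at the root and follows the order of the children. Mark each arc of these tours with probability $1/\sqrt n$. From each root and each marked arc, send a token along the tour until it reaches the next marked arc or the end. The token tells each arc its starting point and the offset from it. W.h.p. this takes $\tilde O(\sqrt n)$ rounds.

Each of the $O(\sqrt n)$ marked arcs then broadcasts the starting point and offset of the token that reached it. From this information every arc computes its position. The total cost is $\tilde O(\sqrt n+D)$ rounds. ∎

### 6.2 The semi-streaming model

*Proof of Theorem 1.2.* We keep all vertex states, trees, tours and stacks in memory. They occupy $\tilde O(n)$ space. Aggregations therefore need no passes, regardless of the number of sets. We apply Corollary 4.5 with $s=1$, so the remaining tasks are trivial.

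The edges of $G$ are accessed in only three places.

1. *Searches.* Whether an edge belongs to $H$ is determined by the stored states of its endpoints. We stream these edges with weight $1$, reversed if required. From memory, we append an edge of weight $n\lambda$ from a new vertex to each source with label $\lambda$. Theorem 2.2 gives the labels and distances as in Lemma 6.1, and one more pass gives the parents. A search thus takes $T'=n^{1/3+o(1)}$ passes.
2. *Ticks.* The greedy algorithm finds the maximal matching in one pass. The rest of the tick is performed in memory.
3. *Splitting.* One pass finds all entries $a$ and their indices $i(a)$.

Set $w=\lceil\sqrt{M^*/T'}\rceil$ in each iteration. The total number of passes is
$$\tilde O(T'+\sqrt{\sigma T'})=n^{o(1)}(n^{1/3}+n^{1/6}\sqrt\sigma).$$
The discovery and finishing times are computed from the stored ordered forest. ∎
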